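\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptions}{Assumptions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\HH}{\mathcal H}
\newcommand{\Jax}{J_{\mathrm{ax}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Extended hyperbolic resonators]{Extended hyperbolic resonators in three dimensions:\\ continuous spectrum and broadband giant fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

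\begin{document}

\begin{abstract}
A cluster of aligned all-dielectric nanoparticles, excited near a simple resonance, is modelled by a permeability with exactly one negative eigenvalue. The field equation is then hyperbolic inside the cluster and elliptic outside. We show that such a resonator can have bands of absolutely continuous spectrum in place of discrete plasmonic resonances. This happens for a non-empty open set of smooth shapes in $\R^3$. For these shapes, the full Maxwell scattering problem satisfies a limiting absorption principle. On an open dense part of the band, the field blows up as the loss tends to zero and the absorbed power has a positive limit. For a generic smooth convex body of revolution, the absolutely continuous spectrum is the whole hyperbolic range, whereas it is empty for ellipsoids. The spectral results also hold for internal gravity waves in three-dimensional containers.
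\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Background and motivation}

Nanoparticles with a high refractive index respond magnetically near their subwavelength resonances. A large cluster of them is described by an effective permeability which is negative in a band of frequencies, see \cite{BBF,CGS}. Cao, Ghandriche and Sini \cite{CGS} proposed to use such a cluster, filling a domain $\Omega$, as an extended plasmonic resonator that generates giant fields. They treat the negative regime for spherical particles. The permeability is then scalar, and the resonances come from the eigenvalues of the Magnetization operator of $\Omega$. They leave the anisotropic case open.

That case is not a perturbation of the isotropic one. If the resonance of the particle is simple, as one expects for a shape without symmetry, then only one eigenvalue of the permeability changes sign. The magnetostatic equation becomes a wave equation in $\Omega$, in which the axis of the particles plays the role of time, and the scattering problem is no longer of Fredholm type. Hyperbolic media have been analyzed in free space \cite{CK} and in special geometries designed for lensing \cite{BN}. Among bounded bodies, the well understood ones are the ellipsoids, which have a complete system of polynomial modes, see \cite{Walker,SGBF}.

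The same difficulty is classical in fluid mechanics, where it is known as the Poincar\'e--Sobolev problem, see \cite{John,Ralston}. Ellipsoidal containers have pure point spectrum \cite{CV}. In other containers, internal waves may focus on attractors \cite{ML}. This was turned into a spectral theory by Colin de Verdi\`ere and Saint-Raymond \cite{CS,CdV} for operators of order zero on manifolds without boundary. Dyatlov, Wang and Zworski \cite{DWZ} then proved absolute continuity for planar containers with a Morse--Smale billiard. Their proof uses the reduction of the planar billiard to a map of the circle. In three dimensions, focusing has been observed in simulations and experiments \cite{PEMSD}. However, we are not aware of any smooth bounded domain of $\R^3$ for which absolutely continuous spectrum had been proved, for either the electromagnetic or the fluid problem.

In this work we find such domains and solve the scattering problem for them. The results are the following.
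\begin{enumerate}
\item If $\Omega$ carries a tangent vector field whose flow strictly narrows the cone of rays, then the spectrum is absolutely continuous in a band, apart from a discrete set of eigenvalues. This is \textbf{Theorem \ref{thm-spec}}.
\item In this band, the Maxwell scattering problem has a limit as the loss tends to zero, and the limit absorbs energy. The fields are giant without any tuning to an eigenvalue. This is \textbf{Theorem \ref{thm-field}}.
\item The condition holds on a non-empty open set of smooth domains. Its axial version holds for generic convex bodies of revolution, at an open dense set of frequencies. This is \textbf{Theorem \ref{thm-shape}}.
\end{enumerate}

The proof rests on a positive commutator estimate in the sense of Mourre \cite{Mourre}. Its use for operators of order zero comes from \cite{CS,CdV}, and its dissipative form from Royer \cite{Royer}. We add three ingredients. First, the conjugate operator is a vector field tangent to $\partial\Omega$, so that glancing rays and characteristic boundary points need no separate analysis. Second, a boundary estimate shows that rapidly oscillating waves carry no energy outside $\Omega$. Third, we construct the vector field in three dimensions by thickening a planar monotone flow.

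\subsection{The effective medium generated by a simple resonance}

In the notation of \cite{CGS}, the effective permittivity is $\mathbf I$, and the effective permeability in $\Omega$ is
\[
\mathbf I+\frac{\eta_0k^2}{\pm c_0c_r^3}\Big(\mathbf I-\frac{\eta_0k^2}{\pm3c_0c_r^3}\mathbf P_0\Big)^{-1}\mathbf P_0 .
\]
Here $\eta_0$ measures the contrast, $\pm c_0$ the detuning and $c_r$ the dilution. For a simple resonance, the polarization tensor has rank one, say $\mathbf P_0=|\mathbf P_0|\,e_3\otimes e_3$. The permeability then equals
\begin{equation}\label{def-mu}
\mu_\lambda:=\mathbf I-\lambda^{-1}e_3\otimes e_3,\qquad\text{with}\qquad
\lambda=\frac13\mp\frac{c_0c_r^3}{\eta_0k^2|\mathbf P_0|}.
\end{equation}
Thus $\lambda$ is an affine function of the detuning, and the medium is hyperbolic exactly when $0<\lambda<1$. We take this medium as our starting point and regard $k>0$ and $\lambda$ as independent parameters. Loss is modelled by replacing $\lambda$ with $z$, $\im z>0$.

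With $\mu=\mu_z$ in $\Omega$ and $\mu=\mathbf I$ outside, we consider
\begin{equation}\label{maxwell}
\Curl E-ik\mu H=0,\qquad \Curl H+ikE=0\qquad\text{in }\R^3,
\end{equation}
with the incident field $H^{Inc}=(\theta\times\mathrm p)e^{ik\theta\cdot x}$ and an outgoing scattered field. Here $\theta$ and $\mathrm p$ are orthogonal unit vectors. Set $\Phi_k(x):=e^{ik|x|}/(4\pi|x|)$ and introduce the magnetization $m:=-z^{-1}\mathbf 1_\Omega H_3$. Then
\begin{equation}\label{rep}
H=H^{Inc}+(k^2+\nabla\Div)\,\Phi_k*(m\,e_3),
\end{equation}
and \eqref{maxwell} is equivalent to the Lippmann--Schwinger equation
\begin{equation}\label{LS}
(A-K-z)\,m=H_3^{Inc}\qquad\text{in }L^2(\Omega).
\end{equation}
Here $Am:=-\partial_3^2\Phi_0*m$ is the \emph{uniaxial Magnetization operator}, and $K$ is the convolution with the weakly singular kernel $k^2\Phi_k+\partial_3^2(\Phi_k-\Phi_0)$. Separating the real and imaginary parts of this kernel gives
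\[
A-K=B_k-i\F^*\F,\qquad
(\F m)(\omega):=\frac{k^{3/2}}{4\pi}\sqrt{1-\omega_3^2}\int_\Omega e^{-ik\omega\cdot x}m(x)\,dx,\quad\omega\in\mathbb S^2,
\]
where $B_k$ is self-adjoint and $B_k-A$ is compact. Hence \eqref{LS} is uniquely solvable for $\im z>0$. We denote its solution by $m_z$. The absorbed power is, up to the factor $k/2$,
\begin{equation}\label{power}
\mathcal P_z(\theta,\mathrm p):=\im(\mu_z)_{33}\int_\Omega|H_3|^2\,dx=\im z\;\|m_z\|^2_{L^2(\Omega)}.
\end{equation}

Equivalently, $Am=\partial_3u|_\Omega$, where the potential $u$ is the finite energy solution of
\begin{equation}\label{var}
\int_{\mathcal O}\nabla u\cdot\nabla\bar\phi=\int_\Omega m\,\partial_3\bar\phi\qquad\text{for all $\phi$ of finite energy in $\mathcal O$},
\end{equation}
with $\mathcal O=\R^3$. Taking $\mathcal O=\Omega$ instead defines a second operator $A_N$. It governs internal gravity waves: in a uniformly stratified Boussinesq fluid filling $\Omega$, with unit buoyancy frequency, the buoyancy satisfies $\partial_t^2\varrho+(1-A_N)\varrho=0$. Both $A$ and $A_N$ are self-adjoint with spectrum in $[0,1]$.

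The rays of the medium \eqref{def-mu} are directed by the null vectors of the Lorentzian form
\[
\g_\lambda(w,w'):=-\mu_\lambda^{-1}w\cdot w'=\frac{\lambda}{1-\lambda}w_3w_3'-w_1w_1'-w_2w_2' .
\]

\begin{assumptions}\phantom{}
\begin{enumerate}
\item[I).] Regularity. The domain $\Omega\subset\R^3$ is bounded, connected and $C^\infty$-smooth, and $\R^3\setminus\overline\Omega$ is connected.
\item[II).] Focusing. We say that $\Omega$ is focusing at $\lambda\in(0,1)$ if there is a smooth vector field $X$ on $\overline\Omega$, tangent to $\partial\Omega$, such that
\begin{equation}\label{focus}
\g_\lambda\big(w,DX(x)w\big)>0\qquad\text{for all }x\in\overline\Omega\text{ and all }w\neq0\text{ with }\g_\lambda(w,w)=0 .
\end{equation}
We denote by $J(\Omega)$ the set of such $\lambda$.
\item[III).] Axial focusing. Let $\Omega$ be a body of revolution about the $x_3$-axis. We say that it is axially focusing at $\lambda$ if there is a rotation invariant $X$ as above, for which \eqref{focus} is required only when $w\cdot(e_3\times x)=0$. We denote by $\Jax(\Omega)$ the set of such $\lambda$.
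\end{enumerate}
\end{assumptions}

By compactness, $J(\Omega)$ and $\Jax(\Omega)$ are open. For a body of revolution and $\ell\in\mathbb Z$, we denote by $L^2_\ell(\Omega)$ the space of functions that depend on the azimuthal angle $\varphi$ through the factor $e^{i\ell\varphi}$. These spaces reduce $A$, $A_N$, $B_k$ and $\F^*\F$.

\subsection{The continuous spectrum and the generated giant fields}

\begin{theorem}\label{thm-spec}
Let $B$ be any of the operators $A$, $A_N$ and $B_k$.
\begin{enumerate}
\item The eigenvalues of $B$ in $J(\Omega)$ have finite multiplicity and do not accumulate in $J(\Omega)$. There is no singular continuous spectrum in $J(\Omega)$, and $J(\Omega)\subset\sigma_{\mathrm{ac}}(B)$.
\item For a body of revolution, the same holds in $\Jax(\Omega)$ for the restriction of $B$ to each $L_\ell^2(\Omega)$.
\end{enumerate}
\end{theorem}

The next theorem concerns the full Maxwell system, with no smallness condition on $k$.

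\begin{theorem}\label{thm-field}
Let $k>0$. In all the limits below, $z\to\lambda$ with $\im z>0$.
\begin{enumerate}
\item For every $\lambda\in J(\Omega)$, the magnetization $m_z$ converges in $H^{-1}(\R^3)$. The fields $(E,H)$ converge in $C^\infty_{\mathrm{loc}}(\R^3\setminus\overline\Omega)$, and the far fields converge uniformly. The absorbed power has a finite limit $\mathcal P_\lambda(\theta,\mathrm p)$. All these limits are continuous in $\lambda$.
\item For every $\lambda$ in an open dense subset of $J(\Omega)$, and for almost every $(\theta,\mathrm p)$,
\[
\mathcal P_\lambda(\theta,\mathrm p)>0\qquad\text{and}\qquad\|H\|_{L^2(\Omega)}\asymp(\im z)^{-1/2}.
\]
\item For a body of revolution, (1) holds in $\Jax(\Omega)$ for each angular component of the solution. Moreover, for every $\lambda$ in an open dense subset of $\Jax(\Omega)$ and almost every $(\theta,\mathrm p)$, we have $\liminf\mathcal P_z(\theta,\mathrm p)>0$.
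\end{enumerate}
\end{theorem}

\begin{remark}
Two comments on \textbf{Theorem \ref{thm-field}}.
\begin{enumerate}
\item For the values of $\lambda$ in (2), the lossless medium absorbs energy and the limiting field is not in $L^2(\Omega)$. For a scalar negative coefficient, a similar band is produced by a corner of the boundary, see \cite{BCC}. Here the boundary is smooth.
\item The giant field of an isotropic resonator requires tuning to an eigenvalue. The one obtained here occurs throughout an interval of detunings and, as the next theorem shows, on an open set of shapes.
\end{enumerate}
\end{remark}

\subsection{The focusing shapes}

Let $\mathcal C$ be the set of smooth bodies of revolution about the $x_3$-axis whose meridian section is convex with positive curvature. With the $C^\infty$ topology of the support function, $\mathcal C$ is a Baire space.

\begin{theorem}\label{thm-shape}\phantom{}
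\begin{enumerate}
\item For every $\lambda\in(0,1)$, there are a smooth domain $\Omega$, diffeomorphic to a ball, and an open interval $I\ni\lambda$ such that $I\subset J(\Psi(\Omega))$ for every smooth diffeomorphism $\Psi$ that is sufficiently $C^2$-close to the identity.
\item For every $\Omega$ in a residual subset of $\mathcal C$, the open set $\Jax(\Omega)$ is dense in $(0,1)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every $\Omega$ in a residual subset of $\mathcal C$, we have $\sigma_{\mathrm{ac}}(A)=\sigma_{\mathrm{ac}}(A_N)=[0,1]$. For such $\Omega$ and every $k>0$, there is an open dense set of $\lambda\in(0,1)$ at which $\liminf_{z\to\lambda}\mathcal P_z>0$ for almost every incident plane wave.
\end{corollary}

The corollary follows at once from the three theorems. For a ball or a spheroid, both operators preserve the polynomials of each degree and thus have pure point spectrum. Hence this behavior is destroyed by arbitrarily small smooth changes of the shape.

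\begin{remark}
We state the limits of these results. They concern the effective medium, and we make no claim about the discrete cluster at zero loss. We do not treat permeabilities with two negative eigenvalues. We do not exclude the discrete embedded eigenvalues allowed by \textbf{Theorem \ref{thm-spec}}. Finally, genericity is proved only among bodies of revolution, and the domains in \textbf{Theorem \ref{thm-shape}}, (1), are not claimed to be convex.
\end{remark}

\subsection{Formal description of the focusing mechanism}

The following picture explains \eqref{focus}, but it is not used in the proofs. A wave with wave vector $\xi$, where $\xi\cdot\mu_\lambda\xi=0$, travels in the direction $w=\mu_\lambda\xi$. Along its path, the derivative of $X\cdot\xi$ is $-\g_\lambda(w,DXw)$, which has a fixed sign. A reflection changes $\xi$ by a multiple of the normal, so it preserves $X\cdot\xi$. Therefore the wave number grows without bound along the reflected rays, and the energy is carried to ever smaller scales.

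The paper is organized as follows. In \textbf{Section \ref{sec-main}}, we state two a-priori estimates and deduce \textbf{Theorems \ref{thm-spec}} and \textbf{\ref{thm-field}}. \textbf{Section \ref{sec-shape}} contains the proof of \textbf{Theorem \ref{thm-shape}}. The two estimates are proved in \textbf{Section \ref{sec-est}} and in the Appendix. Scalar products are antilinear in the first argument, and functions on $\Omega$ are extended by zero.

\section{The spectrum and the fields of a focusing domain}\label{sec-main}

We treat the two focusing conditions together. Either $\lambda\in J(\Omega)$ and $\HH:=L^2(\Omega)$, or $\lambda\in\Jax(\Omega)$ and $\HH:=L^2_\ell(\Omega)$. All operators are restricted to $\HH$.

\subsection{A-priori estimates}

Extend $X$ to a smooth compactly supported field on $\R^3$, rotation invariant in the axial case. Let $\phi_t$ be the flow of $-X$ and $j_t:=\det D\phi_t$. The flow preserves $\Omega$, so
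\[
U_tm:=j_t^{1/2}\,m\circ\phi_t
\]
is a unitary group on $\HH$. We write $U_t=e^{t\D}$ and denote by $\K$ the domain of $\D$, with the graph norm. On $C^\infty(\overline\Omega)$ we have $\D=-X\cdot\nabla-\frac12\Div X$. Hence $H^1(\Omega)\cap\HH$ embeds continuously in $\K$.

\begin{proposition}\label{prop-comm}
Let $B$ be any of $A$, $A_N$ and $B_k$.
\begin{enumerate}
\item The maps $t\mapsto U_tBU_{-t}$ and $t\mapsto\F U_{-t}$ are $C^\infty$ in operator norm.
\item Let $M:=\frac{d}{dt}U_tBU_{-t}\big|_{t=0}$. If $\|m_n\|=1$, $m_n\rightharpoonup0$ and $(B-\lambda)m_n\to0$ in $\HH$, then
\[
\liminf_{n\to\infty}\,\langle m_n,Mm_n\rangle>0 .
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop-lap}
Let $B$ be bounded and self-adjoint on $\HH$, and let $F$ be a bounded operator from $\HH$ to a Hilbert space. Assume that $B$ and $F$ have the properties (1) and (2) above, with $F$ in place of $\F$, and that
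\[
\ker(B-\lambda)\cap\ker F=\{0\}.
\]
Then there is $\delta>0$ such that $(B-iF^*F-z)^{-1}$, as an operator from $\K$ to $\K^*$, extends continuously in norm to $\{\im z\ge0,\ |z-\lambda|\le\delta\}$.
\end{proposition}

The choice $F=0$ is allowed when $\lambda$ is not an eigenvalue of $B$. The proofs of the two propositions are given in \textbf{Section \ref{sec-est}} and in the Appendix.

\subsection{Oscillating waves and non-radiating sources}

\begin{lemma}\label{lem-ess}
Every $\lambda\in(0,1)$ belongs to the essential spectrum of $A$, $A_N$ and $B_k$ on $\HH$.
\end{lemma}

\begin{proof}
Take $0\ne\chi\in C_c^\infty(\Omega)\cap\HH$, supported away from the $x_3$-axis. Set
\[
S:=\sqrt{1-\lambda}\,(x_1^2+x_2^2)^{1/2}+\sqrt\lambda\,x_3,\qquad u_n:=n^{-1}\chi e^{inS},\qquad m_n:=\lambda^{-1}\partial_3u_n .
\]
Then $m_n\rightharpoonup0$ and $\|m_n\|$ is bounded below. Since $\nabla S\cdot\mu_\lambda\nabla S=0$, the functions $\Delta u_n-\partial_3m_n=\Div(\mu_\lambda\nabla u_n)$ tend weakly to zero in $L^2$. They have a fixed compact support in $\Omega$. By the Rellich theorem, the solution of \eqref{var} with source $m_n$ differs from $u_n$ by $o(1)$ in energy. Thus $(A-\lambda)m_n\to0$ and $(A_N-\lambda)m_n\to0$. Finally, $B_k-A$ is compact.
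\end{proof}

\begin{lemma}\label{lem-nonrad}
If $m\in L^2(\Omega)$ and $\F m=0$, then the Fourier transforms satisfy
\[
\widehat{B_km}=s\,\widehat m,\qquad\text{where}\qquad s(\xi):=\frac{\xi_3^2-k^2}{|\xi|^2-k^2}.
\]
In particular, $\ker(B_k-\lambda)\cap\ker\F=\{0\}$ for every $\lambda$.
\end{lemma}

\begin{proof}
The function $\psi:=\Phi_k*m\in H^2_{\mathrm{loc}}(\R^3)$ has zero far field. By Rellich's lemma and the connectedness of the exterior, it vanishes outside $\overline\Omega$. Since $B_km=(A-K)m$, the identities
\[
m=-(\Delta+k^2)\psi,\qquad B_km=-(\partial_3^2+k^2)\psi
\]
hold in the whole space. This gives the formula. The last assertion follows because $s\ne\lambda$ almost everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm-spec}}

If $m$ is an eigenvector of $B$, then $\langle m,(U_tBU_{-t}-B)U_tm\rangle=0$. Dividing by $t$ and letting $t\to0$ gives
\[
\langle m,Mm\rangle=0 .
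\]
By \textbf{Proposition \ref{prop-comm}}, there is therefore no orthonormal sequence of eigenvectors whose eigenvalues tend to $\lambda$. This proves the assertion on the eigenvalues.

Suppose that $\lambda$ is not an eigenvalue. By \textbf{Proposition \ref{prop-lap}} with $F=0$, the function $\langle f,(B-z)^{-1}f\rangle$ is bounded near $\lambda$ for every $f$ in the dense space $\K$. Hence the spectrum is purely absolutely continuous near $\lambda$, and it contains $\lambda$ by \textbf{Lemma \ref{lem-ess}}. The remaining points form a discrete set, and $\sigma_{\mathrm{ac}}(B)$ is closed. This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm-field}}

Set $G(z):=(B_k-i\F^*\F-z)^{-1}$, and let $\HH^1:=H^1(\Omega)\cap\HH$.

\emph{The limits.} By \textbf{Lemma \ref{lem-nonrad}}, \textbf{Proposition \ref{prop-lap}} applies with $F=\F$ at every focusing value $\lambda$. Thus $G(z):\HH^1\to(\HH^1)^*$ is norm continuous up to these values. This gives the convergence of $m_z$ in $H^{-1}(\R^3)$. Outside $\overline\Omega$, the fields and the far fields are obtained from \eqref{rep} by testing $m_z$ against smooth functions, so they converge as well.

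Taking imaginary parts in the equation for $G(z)f$, we obtain
\begin{equation}\label{optical}
a_z(f):=\im z\,\|G(z)f\|^2=\im\langle f,G(z)f\rangle-\|\F G(z)f\|^2 .
\end{equation}
The operator $\F^*$ is bounded from $L^2(\mathbb S^2)$ to $\HH^1$. Hence the right-hand side is jointly continuous in $z$ and $f\in\HH^1$, up to the real axis. Its boundary value $a_\lambda$ is a continuous non-negative quadratic form on $\HH^1$. In view of \eqref{power}, this proves (1) and the first assertion of (3).

\emph{Positivity of the absorption.} Let $f_\theta$ be the projection of $e^{ik\theta\cdot x}$ on $\HH$. Let $Z$ be the set of focusing values $\lambda$ such that $a_\lambda(f_\theta)=0$ for all $\theta$. It is relatively closed, and we claim that it contains no interval.

Suppose that it contains an open interval $I$. By \textbf{Theorem \ref{thm-spec}}, we may shrink $I$ so that it contains no eigenvalue of $B_k$. The null space of $a_\lambda$ is a closed subspace of $\HH^1$, and $\F^*h$ is an integral of the functions $f_\theta$. Therefore
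\[
a_\lambda(\F^*h)=0\qquad\text{for all }\lambda\in I\text{ and }h\in L^2(\mathbb S^2).
\]
By \textbf{Proposition \ref{prop-lap}} with $F=0$, the operator $W(z):=\F(B_k-z)^{-1}\F^*$ is norm continuous up to $I$. The resolvent identity gives
\[
(B_k-z)^{-1}\F^*h=G(z)\,\F^*\big(h-iW(z)h\big).
\]
Consequently, for $\lambda\in I$,
\[
\lim_{z\to\lambda}\ \im z\,\|(B_k-z)^{-1}\F^*h\|^2=a_\lambda\big(\F^*(h-iW(\lambda)h)\big)=0 .
\]
The spectral measure of $\F^*h$ is absolutely continuous on $I$, and we have just shown that its density vanishes there. Thus $\F\,\mathbf 1_I(B_k)=0$.

Choose $[\lambda-r,\lambda+r]\subset I$ with $r>0$. By \textbf{Lemma \ref{lem-ess}}, there is $m\neq0$ in the spectral subspace of $B_k$ for this interval. All the vectors $(B_k-\lambda)^nm$ lie in $\ker\F$. By \textbf{Lemma \ref{lem-nonrad}},
\[
\|(s-\lambda)^n\,\widehat m\|_{L^2}\le r^n\|\widehat m\|_{L^2}\qquad\text{for all }n .
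\]
Hence $\widehat m$ vanishes on the non-empty open set $\{|s-\lambda|>r\}$. Since $\widehat m$ is entire, $m=0$. This contradiction proves the claim.

For $\lambda\notin Z$, the function $\theta\mapsto a_\lambda(f_\theta)$ is real analytic on $\mathbb S^2$ and not identically zero. Hence it is positive almost everywhere. If $\HH=L^2(\Omega)$, then
\[
\mathcal P_\lambda(\theta,\mathrm p)=|(\theta\times\mathrm p)_3|^2\,a_\lambda(f_\theta),
\]
which is positive for almost every $(\theta,\mathrm p)$. By \eqref{rep}, we have $|z|\,\|m_z\|\le\|H\|_{L^2(\Omega)}\le C(1+\|m_z\|)$, and (2) follows from \eqref{power}.

In the axial case, take $\ell=0$. The angular components are orthogonal, so $\mathcal P_z\ge|(\theta\times\mathrm p)_3|^2a_z(f_\theta)$. This gives the second assertion of (3). \qed

\section{Construction of the focusing shapes}\label{sec-shape}

In this section we use the coordinates
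\[
u:=\sqrt{\tfrac{\lambda}{1-\lambda}}\,x_3+x_1,\qquad v:=\sqrt{\tfrac{\lambda}{1-\lambda}}\,x_3-x_1,\qquad y:=x_2,
\]
in which $\g_\lambda=du\,dv-dy^2$. For a planar field $Z=(Z^u,Z^v)$, we set
\[
p:=\partial_vZ^u,\qquad q:=\partial_uZ^v .
\]
The planar null directions are $\partial_u$ and $\partial_v$. Hence the planar version of \eqref{focus} reads $p>0$ and $q>0$.

\subsection{Thickening a planar flow}

\begin{lemma}\label{lem-thick}
Let $D$ be a smooth planar domain diffeomorphic to a disc, with a defining function $\rho$ that is positive in $D$. Let $Z$ be a smooth field such that $Z\cdot\nabla\rho=c\rho$, with $c$ smooth, and such that $p,q>0$ on $\overline D$. Assume that
\begin{equation}\label{psi}
\psi:=\Div Z-c+2\sqrt{pq}>0\qquad\text{at every zero of $Z$ in }\overline D .
\end{equation}
Then there is $h\in C^\infty(\overline D)$ such that
\[
\Omega:=\{(u,v,y):\ (u,v)\in D,\ y^2<\delta^2\rho\,e^{h}\}
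\]
is focusing at $\lambda$ for all small $\delta>0$.
\end{lemma}

\begin{proof}
The flow $\zeta_t$ of $Z$ preserves $\overline D$. Every forward orbit converges to a zero of $Z$. This is a standard property of planar cooperative systems \cite{Hirsch}, and we recall the reason. The velocity $(\dot u,\dot v)$ solves a linear system with positive off-diagonal coefficients. Hence the two closed quadrants in which $\dot u\dot v\ge0$ are forward invariant. Either the velocity enters one of them, or $\dot u\dot v<0$ for all times. In both cases $u$ and $v$ are eventually monotone.

It follows that every invariant probability measure is carried by the zeros of $Z$. Hence, for some $T>0$,
\[
\psi_T:=\frac1T\int_0^T\psi\circ\zeta_t\,dt>0\qquad\text{on }\overline D .
\]
Indeed, otherwise a weak limit of averages along orbit segments would be an invariant measure with $\int\psi\le0$, contrary to \eqref{psi}. Set
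\[
h:=-\frac1T\int_0^T(T-t)\,\psi\circ\zeta_t\,dt,\qquad 2\kappa:=c+Z\cdot\nabla h .
\]
Integration by parts gives $Z\cdot\nabla h=\psi-\psi_T$, that is,
\[
\Div Z-2\kappa+2\sqrt{pq}=\psi_T .
\]

The function $\delta^2\rho e^h-y^2$ has a non-zero gradient on $\partial\Omega$. Thus $\Omega$ is smooth and diffeomorphic to a ball. The field $X:=(Z^u,Z^v,\kappa y)$ is tangent to $\partial\Omega$, because
\[
X\cdot\nabla(\delta^2\rho e^h-y^2)=2\kappa\,(\delta^2\rho e^h-y^2).
\]
A null vector $w=(w_u,w_v,w_y)$ satisfies $w_uw_v=w_y^2\ge0$. Since $|y|\le C\delta$ in $\Omega$, we find
\begin{align*}
2\g_\lambda(w,DXw)&=q\,w_u^2+p\,w_v^2+(\Div Z-2\kappa)\,w_uw_v-2y\,w_y\,(w_u\partial_u\kappa+w_v\partial_v\kappa)\\
&=\big(\sqrt q\,w_u-\sqrt p\,w_v\big)^2+\psi_T\,w_uw_v+O(\delta)|w|^2 .
\end{align*}
The sum of the first two terms is positive for every null $w\ne0$, and it does not depend on $\delta$. By compactness, \eqref{focus} holds for small $\delta$.
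\end{proof}

\subsection{Proof of Theorem \ref{thm-shape}, (1)}

We construct $D$ and $Z$ satisfying the hypotheses of \textbf{Lemma \ref{lem-thick}}.

\emph{Step 1: a tangent field with $p,q>0$.} For small $\varepsilon>0$, set
\[
\rho_0:=1-u^2-v^2,\qquad\rho_1:=4uv(u^2-v^2),\qquad\rho:=\rho_0+\varepsilon\rho_1 .
\]
Let $D$ be the component of $\{\rho>0\}$ containing the origin. It is a small perturbation of the unit disc. Set also
\[
Z_0:=(u-u^3,\,-v+v^3),\qquad Z_1:=(v,u),\qquad c_*:=2(v^2-u^2).
\]
A direct computation gives
\[
Z_0\cdot\nabla\rho_0=c_*\rho_0,\qquad Z_0\cdot\nabla\rho_1+Z_1\cdot\nabla\rho_0=c_*\rho_1-4uv\,\rho_0^2 .
\]
Substituting $\rho_0=\rho-\varepsilon\rho_1$ in the last term, we obtain
\[
(Z_0+\varepsilon Z_1)\cdot\nabla\rho=(c_*+O(\varepsilon))\,\rho+\varepsilon^2R ,
\]
where $R$ is a polynomial with coefficients bounded in $\varepsilon$. Let $\chi$ be a fixed cut-off, supported in a thin annulus and equal to $1$ near the unit circle. Define
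\[
\widetilde Z:=Z_0+\varepsilon Z_1-\varepsilon^2\chi R\,\frac{\nabla\rho}{|\nabla\rho|^2}.
\]
In a fixed neighborhood of the closed unit disc, we have $\widetilde Z\cdot\nabla\rho=\tilde c\rho$ with $\tilde c$ smooth and $\tilde c=c_*+O(\varepsilon)$. The off-diagonal derivatives $\tilde p$ and $\tilde q$ equal $\varepsilon+O(\varepsilon^2)$, so they are positive.

\emph{Step 2: the zeros.} In the closed unit disc, the zeros of $Z_0$ are $(0,0)$, $(0,\pm1)$ and $(\pm1,0)$, and they are non-degenerate. Hence $\widetilde Z$ has exactly one zero near each of them, and no other zero in $\overline D$. At the last four zeros $\tilde c\neq0$, so these lie on $\partial D$.

The origin remains a zero, and $\psi=2\varepsilon$ there. Since $\Div Z_0-c_*=v^2-u^2$, we have $\psi=1+O(\varepsilon)$ at the zeros near $(0,\pm1)$. The two remaining zeros are
\[
P_\pm=\pm\big(1+O(\varepsilon),\ \varepsilon+O(\varepsilon^2)\big).
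\]
At these points, $\tilde c=-2+O(\varepsilon)$, $\rho_u=\mp2+O(\varepsilon)$ and $\rho_v=\pm2\varepsilon+O(\varepsilon^2)$. In particular, $\tilde c<0$ and $\rho_u\rho_v<0$ at $P_\pm$. From now on $\varepsilon$ is fixed.

\emph{Step 3: correction at $P_\pm$.} Let $\chi_1\ge0$ be smooth, equal to $1$ near $P_\pm$, and supported in small neighborhoods of these points in which $\tilde c<0$ and $\rho_u\rho_v<0$. For $N,\sigma>0$, set
\[
Z:=\widetilde Z+N\chi_1\,\tau(\rho)\,(\rho_v,\rho_u),\qquad\tau(\rho):=\sigma\tanh(\rho/\sigma).
\]
Then $Z\cdot\nabla\rho=c\rho$, where
\[
c=\tilde c+2N\chi_1\,\frac{\tau(\rho)}{\rho}\,\rho_u\rho_v
\]
is negative on the support of $\chi_1$. Thus $Z$ has no zero inside $D$ on this support. Since $Z=\widetilde Z$ on $\partial D$, the zeros in $\overline D$ are unchanged. Moreover,
\[
p=\tilde p+N\chi_1\tau'(\rho)\rho_v^2+O(N\sigma),\qquad q=\tilde q+N\chi_1\tau'(\rho)\rho_u^2+O(N\sigma).
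\]
At $P_\pm$, we have $\tau=0$ and $\tau'=1$. There, $\Div Z$ and $c$ both change by $2N\rho_u\rho_v$, while $\sqrt{pq}\ge N|\rho_u\rho_v|$. We first choose $N$ so large that $\psi(P_\pm)>0$. We then choose $\sigma$ so small that $p,q>0$ on $\overline D$. Now \textbf{Lemma \ref{lem-thick}} gives a focusing domain $\Omega$.

\emph{Step 4: stability.} If $\Psi$ is $C^2$-close to the identity, then $\Psi_*X$ is $C^1$-close to $X$ and tangent to $\partial\Psi(\Omega)$. The strict inequality \eqref{focus} persists for this field and for all nearby values of $\lambda$. \qed

\subsection{The meridian billiard}

Let $\Omega\in\mathcal C$, and let $D$ be its section by the plane $y=0$. Let $\gamma_u$ be the involution of $\partial D$ that exchanges the two points with the same value of $u$, and define $\gamma_v$ in the same way. Both are smooth and reverse the orientation. The billiard map is $\gamma:=\gamma_u\circ\gamma_v$, as in \cite{John,DWZ}. It is called \emph{Morse--Smale} if it has periodic points and all of them are hyperbolic.

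\begin{lemma}\label{lem-MS}
If $\gamma$ is Morse--Smale, then $\lambda\in\Jax(\Omega)$.
\end{lemma}

\begin{proof}
We orient $\partial D$ counterclockwise in the $(u,v)$-plane, so that vector fields on $\partial D$ have a sign. We denote their pull-back by a star.

\emph{Step 1: a field on the boundary.} The first construction is that of an escape function, compare \cite{CS,DWZ}. Choose smooth fields $\eta_1,\eta_2\ge0$ with $\eta_1+\eta_2>0$, such that $\eta_1$ vanishes near the attracting periodic points and $\eta_2$ vanishes near the repelling ones. An orbit segment of length $n$ that ends in the support of $\eta_1$ spends all but a bounded number of steps near the repelling points. The derivative of $\gamma^n$ along it is therefore exponentially large. The same holds for $\gamma^{-1}$ and $\eta_2$. Hence
\[
\eta:=\sum_{n\ge0}(\gamma^n)^*\eta_1-\sum_{n\ge1}(\gamma^{-n})^*\eta_2
\]
converges uniformly, and $\eta-\gamma^*\eta=\eta_1+\eta_2>0$. By approximation, we may assume that $\eta$ is smooth and still satisfies $\eta>\gamma^*\eta$.

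The field $\eta_u:=\eta+\gamma_u^*\eta$ is invariant under $\gamma_u$. The field $\eta_v:=\gamma_u^*\eta+\gamma_v^*\gamma_u^*\eta$ is invariant under $\gamma_v$. Moreover, $\eta_u-\eta_v=\eta-\gamma^*\eta>0$. Set $h:=(\eta_u+\eta_v)/2$, so that $\eta_v<h<\eta_u$. Since both involutions reverse signs,
\begin{equation}\label{h-ineq}
h-\gamma_u^*h<0\qquad\text{and}\qquad h-\gamma_v^*h>0 .
\end{equation}

\emph{Step 2: extension to $D$.} On each chord $u=\mathrm{const}$, let $Z^u=\alpha(u)+\beta(u)v$ be the affine function that equals $du(h)$ at both ends. As a function on $\partial D$, its slope is
\[
\beta=\frac{du(h-\gamma_u^*h)}{v-v\circ\gamma_u}.
\]
The denominator and the tangential derivative of $u$ vanish only at the two fixed points of $\gamma_u$, and these zeros are simple. Elsewhere they have opposite signs. By \eqref{h-ineq}, $\beta$ is smooth and positive on $\partial D$.

Both $\beta$ and $\alpha=du(h)-\beta v$ are invariant under $\gamma_u$. Near a fixed point, there is a coordinate $s$ in which $u=u_0\pm s^2$ and $\gamma_u(s)=-s$. By Whitney's theorem, a smooth even function of $s$ is a smooth function of $s^2$. Hence $\alpha$ and $\beta$ are smooth functions of $u$, and $Z^u$ is smooth on $\overline D$ with $p>0$. The same construction along the chords $v=\mathrm{const}$ gives $Z^v$ with $q>0$. On $\partial D$ we have $Z=h$, so $Z$ is tangent.

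\emph{Step 3: rotation.} The reflection $x_1\mapsto-x_1$ preserves $D$ and $\g_\lambda$. After averaging $Z$ with its image, we may assume that its $x_1$-component is odd in $x_1$ and its $x_3$-component is even. By Whitney's theorem again, rotating $Z$ about the axis gives a smooth field $X$ on $\overline\Omega$. A vector $w$ with $w\cdot(e_3\times x)=0$ lies in a meridian plane through $x$, and $DX$ acts as $DZ$ in this plane. This is the axial focusing condition.
\end{proof}

\subsection{Proof of Theorem \ref{thm-shape}, (2)}

Fix an open interval $I\subset(0,1)$. The set of $\Omega\in\mathcal C$ for which $\Jax(\Omega)$ meets $I$ is open, by the stability argument used above. We show that it is dense. The theorem then follows by intersecting over all intervals with rational endpoints.

Fix $\Omega\in\mathcal C$ and write $\gamma_\lambda$ for its billiard map. Since the curvature is positive, turning a chord about one endpoint moves the other endpoint in the same sense, with non-zero speed. As $\lambda$ varies, the two null directions turn in opposite senses. Since $\gamma_u$ reverses the orientation, the two contributions add up, and $\partial_\lambda\gamma_\lambda$ never vanishes. For such a monotone family, the rotation number is continuous and is strictly monotone wherever it is irrational, see \cite[Section 11.1]{KH}. Hence some $\gamma_{\lambda_0}$, with $\lambda_0\in I$, has a periodic point, say of period $n$.

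The set $\{(P,\lambda):\gamma_\lambda^n(P)=P\}$ is locally the graph of a smooth function $\lambda(P)$. Its critical points are exactly the non-hyperbolic periodic points. By Sard's theorem, applied for every period, all periodic points of $\gamma_\lambda$ are hyperbolic for almost every $\lambda$.

Suppose first that $\gamma_{\lambda_0}^n$ is not the identity. By monotonicity, $\gamma_\lambda^n$ then has a fixed point for all $\lambda$ in a one-sided neighborhood of $\lambda_0$. Almost every such $\lambda$ is Morse--Smale, and \textbf{Lemma \ref{lem-MS}} shows that $\Jax(\Omega)$ meets $I$.

Suppose now that $\gamma^n_{\lambda_0}$ is the identity. Choose a closed billiard polygon that contains no point of the axis as a vertex and no fixed point of $\gamma_u$ or $\gamma_v$. Its vertices are distinct. Its multiplier is the product over the vertices of $|dv/du|^{\pm1}$, where $dv/du$ is the slope of $\partial D$. The exponent is $+1$ when the polygon arrives along a chord $u=\mathrm{const}$, and $-1$ otherwise.

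Pick a vertex $P$, with mirror image $P'$. We perturb $\partial D$ slightly and symmetrically near $P$ and $P'$, keeping these points fixed and changing the slope. The polygon persists. If $P'$ is not a vertex, the multiplier changes. If $P'$ is a vertex, the reflection maps the polygon to itself. It fixes no vertex, and it fixes no edge since it exchanges $u$ and $v$. Hence it preserves the direction of travel. The factors at $P$ and $P'$ are then equal, and the multiplier changes again. After the perturbation, $\gamma^n_{\lambda_0}$ has a fixed point and is not the identity. The previous case applies, which proves the density. \qed

\section{A-priori estimates for the commutator}\label{sec-est}

In this section we prove \textbf{Proposition \ref{prop-comm}}. We write $\mu:=\mu_\lambda$, and $u$ denotes again the potential. The main step is the following boundary estimate. It is the only place where we need that $\mu$ has one negative eigenvalue and not two.

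\subsection{The energy outside the resonator}

\begin{lemma}\label{lem-half}
For a unit vector $\nu$, let $\mu^\nu$ equal $\mu$ on $\{x\cdot\nu<0\}$ and $\mathbf I$ on $\{x\cdot\nu>0\}$. For every $\varepsilon>0$, there is $C_\varepsilon$, independent of $\nu$, such that
\[
\|\nabla u\|^2_{L^2(x\cdot\nu>0)}\le\varepsilon\|\nabla u\|^2_{L^2(\R^3)}+C_\varepsilon\|f\|^2_{L^2(\R^3)}
\]
whenever $u\in H^1(\R^3)$, $f\in L^2(\R^3)^3$ and $\Div(\mu^\nu\nabla u)=\Div f$.
\end{lemma}

\begin{proof}
We take the Fourier transform in the tangential variables and rescale. It suffices to prove the same estimate in one variable $s$, uniformly for unit vectors $\xi\perp\nu$. The gradient becomes $\nabla_\xi v:=v'\nu+iv\xi$, and the equation becomes
\[
\int_\R\mu^\nu\nabla_\xi v\cdot\overline{\nabla_\xi\phi}\,ds=\int_\R f\cdot\overline{\nabla_\xi\phi}\,ds\qquad\text{for all }\phi\in H^1(\R).
\]
Note that $|\nabla_\xi v|^2=|v'|^2+|v|^2$.

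If the estimate fails, there are $\nu_n,\xi_n,f_n$ and solutions $v_n$ such that
\[
\|v_n\|_{H^1(\R)}=1,\qquad\|f_n\|_{L^2}\to0,\qquad\|v_n\|^2_{H^1(0,\infty)}\ge\varepsilon .
\]
Along a subsequence, $(\nu_n,\xi_n)\to(\nu,\xi)$, and $v_n$ converges weakly to a solution $v\in H^1(\R)$ of the homogeneous equation. Testing with $v_n-v_n(0)e^{-s}\in H_0^1(0,\infty)$ shows that this function tends to zero in $H^1(0,\infty)$. Hence $|v(0)|^2\ge\varepsilon$.

On $s<0$, the function $v$ solves an equation with constant coefficients, whose characteristic polynomial is
\[
P(\tau)=(\xi+\tau\nu)\cdot\mu\,(\xi+\tau\nu).
\]
This polynomial is not identically zero, because a Lorentzian form does not vanish on a plane. Since $v$ is non-zero and square integrable on $s<0$, the polynomial has a non-real root. Therefore $\mu$ is definite on the plane spanned by $\nu$ and $\xi$. As $\mu$ has only one negative eigenvalue, it is positive definite on this plane. Testing the homogeneous equation with $v$ now gives $v=0$, a contradiction.
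\end{proof}

\begin{lemma}\label{lem-ext}
Let $m_n\rightharpoonup0$ and $(A-\lambda)m_n\to0$ in $L^2(\Omega)$. Then the potentials $u_n$, given by \eqref{var} with $\mathcal O=\R^3$, satisfy $\|\nabla u_n\|_{L^2(\R^3\setminus\Omega)}\to0$.
\end{lemma}

\begin{proof}
The sequence $\nabla u_n$ is bounded in $L^2(\R^3)$, and $u_n\to0$ in $L^2_{\mathrm{loc}}$. Let $\mu^\Omega$ equal $\mu$ in $\Omega$ and $\mathbf I$ outside. Since $m_n=\lambda^{-1}\partial_3u_n+o(1)$ in $L^2(\Omega)$, equation \eqref{var} gives
\begin{equation}\label{approx}
\Div(\mu^\Omega\nabla u_n)=\Div f_n,\qquad\text{with}\quad f_n\to0\ \text{in }L^2(\R^3).
\end{equation}
For fixed $\chi\in C_c^\infty(\R^3)$, the sequence $\chi u_n$ satisfies an equation of the same form. Indeed, the additional terms are of two kinds. The term $\Div(u_n\mu^\Omega\nabla\chi)$ already has this form. The others have a fixed compact support and tend weakly to zero in $L^2$, so they are divergences of fields that tend to zero in $L^2(\R^3)$.

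Fix $\varepsilon>0$, and choose $\eta\in(0,1/10)$ with $C_\varepsilon\eta^2\le\varepsilon$. Cover $\partial\Omega$ by finitely many balls, in each of which the boundary is flattened by a map whose Jacobian matrix is within $\eta$ of the identity. Choose cut-offs $\chi_j$ supported in these balls, with $\sum\chi_j^2\le1$ and with equality near $\partial\Omega$.

After flattening, the coefficient differs from some $\mu^\nu$ by $O(\eta)$. We move this difference to the right-hand side and apply \textbf{Lemma \ref{lem-half}}. This gives
\[
\|\chi_j\nabla u_n\|^2_{L^2(\R^3\setminus\Omega)}\le C\varepsilon\,\|\chi_j\nabla u_n\|^2_{L^2(\R^3)}+o(1),
\]
with $C$ independent of $\varepsilon$ and $j$. We sum over $j$.

On the rest of the exterior, the distance to $\Omega$ is bounded below. There the map $m\mapsto\nabla u$ has a square integrable kernel, so $\nabla u_n\to0$ in $L^2$. Thus $\limsup\|\nabla u_n\|^2_{L^2(\R^3\setminus\Omega)}\le C\varepsilon$, and $\varepsilon$ is arbitrary.
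\end{proof}

\subsection{Proof of Proposition \ref{prop-comm}}

\emph{Step 1: the compact parts.} The kernel $\kappa$ of $K$ satisfies $|\partial^\alpha\kappa(x)|\le C_\alpha|x|^{-1-|\alpha|}$ on bounded sets. The kernel of $U_tKU_{-t}$ is
\[
j_t(x)^{1/2}\,\kappa\big(\phi_t(x)-\phi_t(y)\big)\,j_t(y)^{1/2}.
\]
Locally in $t$, the quantity $|\phi_t(x)-\phi_t(y)|$ is comparable to $|x-y|$, and the $t$-derivatives of $\phi_t(x)-\phi_t(y)$ are $O(|x-y|)$. Hence all $t$-derivatives of the kernel are $O(|x-y|^{-1})$, which is square integrable on $\Omega\times\Omega$. The family is thus smooth in the Hilbert--Schmidt norm. The same holds for its real part, and for $\F U_{-t}$, whose kernel is smooth in $t$.

Compact terms do not affect (2). It remains to treat $B=A$ and $B=A_N$.

\emph{Step 2: the commutator.} Changing variables in \eqref{var}, we find that $U_tBU_{-t}\,m=b_t\cdot\nabla u^t$, where $u^t$ solves
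\[
\int_{\mathcal O}\mathsf G_t\nabla u^t\cdot\nabla\bar\phi=\int_\Omega m\,b_t\cdot\nabla\bar\phi,\qquad
b_t:=j_t^{1/2}D\phi_t^{-1}e_3,\qquad\mathsf G_t:=j_t\,D\phi_t^{-1}D\phi_t^{-T}.
\]
The coefficients are smooth in $t$ with values in $L^\infty$, and $\mathsf G_t$ is uniformly elliptic. This proves (1). Differentiating at $t=0$ gives
\begin{equation}\label{M-form}
\langle m,Mm\rangle=2\re\int_\Omega\bar m\;b'\cdot\nabla u-\int_{\mathcal O}\mathsf G'\nabla u\cdot\nabla\bar u ,
\end{equation}
where
\[
b'=DX\,e_3-\tfrac12(\Div X)\,e_3,\qquad\mathsf G'=DX+DX^T-(\Div X)\,\mathbf I .
\]

Let $m_n$ be as in (2), and let $u_n$ be its potential, taken with zero mean if $\mathcal O=\Omega$. Then $u_n\to0$ in $L^2$ on bounded sets, and $m_n=\lambda^{-1}\partial_3u_n+o(1)$. If $\mathcal O=\R^3$, the exterior part of \eqref{M-form} tends to zero by \textbf{Lemma \ref{lem-ext}}. In both cases we obtain
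\begin{equation}\label{q-form}
\langle m_n,Mm_n\rangle=\int_\Omega Q(x,\nabla u_n)\,dx+o(1),\qquad
Q(x,\xi):=(\Div X)\,\xi\cdot\mu\xi-2\,\xi\cdot DX\,\mu\xi .
\end{equation}
Here real quadratic forms are extended to complex vectors as Hermitian forms.

\emph{Step 3: positivity.} If $\xi\cdot\mu\xi=0$, then $w:=\mu\xi$ is null for $\g_\lambda$, and
\[
Q(x,\xi)=2\g_\lambda(w,DXw).
\]
Set $Y:=0$ in the focusing case and $Y:=e_3\times x$ in the axial case. Since $Y\cdot w=Y\cdot\xi$, the assumption and compactness give a constant $C$ such that $Q(x,\xi)+C(Y\cdot\xi)^2$ is positive for all $x\in\overline\Omega$ and all $\xi\ne0$ with $\xi\cdot\mu\xi=0$.

We now use Finsler's lemma \cite{Finsler}: a real quadratic form that is positive on the non-zero null vectors of a second form becomes positive definite after adding a suitable multiple of that form. The multiple can be chosen locally constant in $x$. A partition of unity then gives a real function $\beta\in C_c^\infty(\R^3)$ and $c>0$ such that
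\begin{equation}\label{finsler}
Q(x,\xi)+C(Y\cdot\xi)^2+\beta(x)\,\xi\cdot\mu\xi\ge c|\xi|^2\qquad\text{for all }x\in\overline\Omega,\ \xi\in\R^3 .
\end{equation}

The two added terms do not contribute in the limit. In the axial case, $Y\cdot\nabla u_n=i\ell u_n\to0$ in $L^2(\Omega)$. Next, test \eqref{var} with $\beta u_n$. Using $m_n=\lambda^{-1}\partial_3u_n+o(1)$, and \textbf{Lemma \ref{lem-ext}} when $\mathcal O=\R^3$, we get
\[
\int_\Omega\beta\,\mu\nabla u_n\cdot\nabla\bar u_n\to0 .
\]
Since $\|\partial_3u_n\|_{L^2(\Omega)}\to\lambda$, the relations \eqref{q-form} and \eqref{finsler} give
\[
\liminf_{n\to\infty}\,\langle m_n,Mm_n\rangle\ge c\lambda^2>0 .
\]
This proves \textbf{Proposition \ref{prop-comm}}. \qed

\section{Appendix: The limiting absorption estimate}

We prove \textbf{Proposition \ref{prop-lap}} by Mourre's differential inequality \cite{Mourre}, in the dissipative form of \cite{Royer}. Since all the operators involved are bounded, the argument is short. Set $\Gamma:=F^*F$.

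\emph{Step 1: a strict inequality.} There are $\beta,c>0$ such that
\begin{equation}\label{strict}
M+\beta\,\Gamma+\beta\,(B-\lambda)^2\ge c .
\end{equation}
Otherwise, there are unit vectors $m_n$ with
\[
\langle m_n,Mm_n\rangle+n\|Fm_n\|^2+n\|(B-\lambda)m_n\|^2<1/n .
\]
Then $Fm_n\to0$ and $(B-\lambda)m_n\to0$. Every weak limit point lies in $\ker(B-\lambda)\cap\ker F$, so $m_n\rightharpoonup0$. This contradicts property (2).

\emph{Step 2: the regularized resolvent.} For $0<\varepsilon\le\varepsilon_0$, $\im z\ge0$ and $|z-\lambda|\le\delta$, set
\[
L_\varepsilon:=B-z-i\Gamma-i\varepsilon M .
\]
Let $f=L_\varepsilon m$. By \eqref{strict},
\[
-\im\langle m,f\rangle\ge(1-\varepsilon\beta)\|Fm\|^2+\varepsilon c\|m\|^2-\varepsilon\beta\|(B-\lambda)m\|^2 .
\]
On the other hand,
\[
\|(B-\lambda)m\|\le\|f\|+\|F\|\,\|Fm\|+(\delta+\varepsilon\|M\|)\,\|m\| .
\]
For small $\varepsilon_0$ and $\delta$, these two inequalities give
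\begin{equation}\label{quad}
\varepsilon\|m\|^2+\|Fm\|^2\le C\big(|\langle m,f\rangle|+\varepsilon\|f\|^2\big).
\end{equation}
The same holds for $L_\varepsilon^*$. Hence $G_\varepsilon:=L_\varepsilon^{-1}$ exists and $\|G_\varepsilon\|\le C/\varepsilon$. Let $N_\varepsilon:=1+\|G_\varepsilon\|_{\K\to\K^*}$. For $\|f\|_\K\le1$, \eqref{quad} yields
\begin{equation}\label{bounds}
\|G_\varepsilon f\|+\|G_\varepsilon^*f\|\le C\varepsilon^{-1/2}N_\varepsilon^{1/2},\qquad
\|FG_\varepsilon f\|+\|FG_\varepsilon^*f\|\le CN_\varepsilon^{1/2}.
\end{equation}

\emph{Step 3: the differential inequality.} By property (1), the operators $B$, $M$, $\Gamma$ and $G_\varepsilon$ preserve $\K$. Moreover, $[\D,B]=M$, the commutator $[\D,M]$ is bounded, and
\[
[\D,\Gamma]=F'^*F+F^*F',\qquad\text{where }F':=\tfrac{d}{dt}FU_{-t}\big|_{t=0}\text{ is bounded}.
\]
We have $\partial_\varepsilon G_\varepsilon=iG_\varepsilon MG_\varepsilon$ and $M=[\D,L_\varepsilon]+i[\D,\Gamma]+i\varepsilon[\D,M]$. Therefore
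\[
\partial_\varepsilon G_\varepsilon=i\,(G_\varepsilon\D-\D G_\varepsilon)-G_\varepsilon(F'^*F+F^*F')G_\varepsilon-\varepsilon\,G_\varepsilon[\D,M]G_\varepsilon .
\]
Estimating each term with \eqref{bounds}, we obtain
\[
\|\partial_\varepsilon G_\varepsilon\|_{\K\to\K^*}\le C\varepsilon^{-1/2}N_\varepsilon .
\]
By Gronwall's lemma, $N_\varepsilon$ is bounded uniformly in $\varepsilon$ and $z$. Consequently $G_\varepsilon$ converges as $\varepsilon\to0$, in the norm of operators from $\K$ to $\K^*$, uniformly in $z$. Each $G_\varepsilon$ is continuous in $z$, and for $\im z>0$ the limit is $(B-i\Gamma-z)^{-1}$. This proves \textbf{Proposition \ref{prop-lap}}. \qed

\end{document}
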